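\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
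\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm1}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Optimal Rate for Edge Statistics of Lozenge Tilings]{Edge Statistics for Lozenge Tilings of Polygons:\\ The Optimal Rate of Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the speed at which the edge statistics of uniformly random lozenge tilings approach the Airy line ensemble. For every simply connected polygon of size $n$, with no genericity assumption, and at every regular point of its arctic boundary, the finite-dimensional distributions converge at rate $n^{-1/3}$ once the usual centering is shifted by at most $(\log n)^C$ lattice steps. This rate is optimal. For the extreme path, the error is a pure lattice effect up to $n^{-2/3+o(1)}$, which gives the sharp constant in its Kolmogorov distance to the Tracy--Widom law. The same rates hold on non-polygonal domains with a frozen facet. The proof writes the correlation kernel as a double contour integral of an unknown function, and controls that function through correlation inequalities.
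\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A uniformly random lozenge tiling of a large domain separates into frozen facets and a liquid region. The interface between them follows a deterministic curve, the arctic boundary \cite{CLP,CKP}, which is algebraic if the domain is a polygon \cite{KO,ADPZ}. On a domain of size $n$, the lattice paths next to this curve fluctuate on the scale $n^{1/3}$, and their expected scaling limit is the Airy line ensemble \cite{PS,CH}.

Results of this type were first derived from explicit correlation kernels, for the Aztec diamond \cite{Joh}, hexagons \cite{BKMM}, and trapezoids \cite{Pet,DM}. Aggarwal and Huang \cite[Theorem 2.10]{AH}, building on \cite{H1}, then proved convergence to the Airy line ensemble for simply connected polygons whose entire arctic boundary satisfies four genericity conditions. Later works treat the cusps of generic polygons \cite{HYZ}, and the edges of Markov chains that include certain tiling models \cite{HXX}. Huang \cite{H2} has recently constructed a global approximation to the inverse Kasteleyn matrix, in order to prove Gaussian free field fluctuations. It applies to polygons whose sides cycle through the three lattice directions, whose liquid region is connected, and whose height is not forced at any interior point. It may be possible to extract edge estimates for that class from \cite{H2}; we do not use it here.

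This paper concerns the speed of convergence. The theorem of \cite{AH} comes from a comparison with hexagons and provides no rate. For several solvable growth models, Ferrari and Frings \cite{FF} found that the leading correction to the limit law has order $n^{-1/3}$, and consists of a shift and a lattice effect; see \cite{JM,SX} for rates in random matrix theory. We show that the same picture is universal for lozenge tilings. We know of no earlier rate for general polygons, even generic ones.

\begin{thm1}[Theorem \ref{main} and Corollary \ref{sharp} below]
Consider a uniformly random lozenge tiling of any simply connected polygon, dilated by $n$, and a regular point of its arctic boundary. After a deterministic shift by at most $(\log n)^C$ lattice steps, the finite-dimensional distributions of the rescaled paths near this point are within $\OO(n^{-1/3})$ of those of the Airy line ensemble. Under the best affine normalization, the Kolmogorov distance between the extreme path and the Tracy--Widom law is asymptotic to an explicit positive multiple of $n^{-1/3}$.
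\end{thm1}

Regularity is a condition on the chosen point alone. The rest of the arctic boundary may have tacnodes or cuspidal turning points, and the liquid region may be disconnected. In particular, the conclusion of \cite[Theorem 2.10]{AH} follows at regular points without its genericity assumption. The same rates hold on non-polygonal domains, with a normalization depending on $n$ (Theorem \ref{general}). We do not prove that the shift is bounded. With no shift at all, our bound is $n^{-1/3}(\log n)^C$, which is optimal only up to the logarithm.

The proof uses neither a solvable reference model nor an optimal concentration estimate. We first remove a piece of the facet, so that the domain acquires a corner like that of a hexagon. Near this corner the correlation kernel is exactly a double contour integral, of the kind familiar from \cite{Pet,DK}. It involves one unknown function $T(z,\zeta)$, with $T(z,z)=1$. A monomer inequality from the analysis of the permanent \cite{JSV}, bulk universality \cite{Agg}, and a mountain pass argument give $T=e^{h(z)-h(\zeta)}\Theta(z,\zeta)$, with $h$ analytic and $|\Theta|\le n^C$. Next, $T$ is a generating function for the maximal difference between the extreme path and an independent random walk, reminiscent of the identities in \cite{Rai,EJS}. This yields two positivity properties, which force $\Theta$ to be bounded near the diagonal. Steepest descent then gives the rates.

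It remains to compare $h$ with its limit. For a polygon, $T$ is an entry of a matrix of bounded size, which leads to a differential equation of bounded degree. This is close in spirit to Okounkov's quantized limit shape \cite{Oko}. We use it to compare the polygons of sizes $n$ and $n^L$ by a maximum principle on the Riemann sphere. No classification of the singularities of the limit shape is needed.

Section \ref{Results} states the results, and Section \ref{Convergence} deduces them from three propositions. Section \ref{Exact} contains the exact formulas and Section \ref{Apriori} the polynomial bound. The three propositions are proved in Section \ref{ProofKernel}, Section \ref{Centering}, and Appendix \ref{Freezing}.

\subsection*{Notation}
The letters $c$ and $C$ denote positive constants that do not depend on $n$ and may change between occurrences. We always take $n$ large. An analytic function is called \emph{real} if it commutes with complex conjugation.

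\section{Results}\label{Results}

\subsection{Tilings and Bernoulli Walks}

We follow the conventions of \cite[Section 2]{AH}. The triangular lattice has vertex set $\mathbb{Z}^2$ and edges in the directions $(1,0)$, $(0,1)$, $(1,1)$. The \emph{site} $(x,t)$ is the edge from $(x,t)$ to $(x+1,t)$. The triangle above it is \emph{black}, the one below it is \emph{white}, and both are given the coordinates $(x,t)$. So, the white triangle $(x,t)$ is adjacent to the black triangles $(x,t)$, $(x,t-1)$, and $(x-1,t-1)$. We write $w\sim b$ for adjacency. A \emph{domain} is a union of triangles homeomorphic to a closed disk, and a \emph{tiling} is a perfect matching of its triangles.

A site is \emph{empty} if its two triangles are matched with each other, and \emph{occupied} otherwise. The occupied sites form non-intersecting \emph{Bernoulli walks}, that is, paths with steps $(0,1)$ and $(1,1)$. The \emph{height function} $\mathsf{H}$, defined on vertices, increases by one when a walk is crossed from left to right. It is nondecreasing in the directions $(1,0)$, $(1,1)$, $(0,-1)$, and its boundary values do not depend on the tiling. Walks are labeled so that $\sH(\mathsf{x}_i(t)+1,t)=i$. If several walks share a label, we mean the one on the horizontal chord of the domain under consideration.

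\subsection{Limit Shapes and Regular Points}

Let $\sR_n$ be tileable domains such that $n^{-1}\sR_n$ and its rescaled boundary heights converge, in the sense of \cite[Section 2.3]{AH}, to a bounded region $\mathfrak{R}$ with piecewise smooth simple boundary and a function on $\partial\mathfrak{R}$. For a uniformly random tiling, $n^{-1}\sH(n\,\cdot)$ then converges uniformly in probability to a \emph{limit shape} $H^*$ \cite{CKP}. The \emph{liquid region} $\mathfrak{L}$ is the open set on which all three lozenges have positive limiting density, and $\partial\mathfrak{L}$ is the \emph{arctic boundary}. On $\mathfrak{L}$, the \emph{complex slope} $f$ is the point of the lower half-plane with $\arg f=-\pi\partial_xH^*$ and $\arg(1+f)=\pi\partial_tH^*$.

In the \emph{polygonal case}, $\mathfrak{R}=\fP$ is the interior of a simple polygon with sides in the lattice directions, and $\sR_n=n\overline{\fP}$. Here $n$ ranges over the integers for which this is a tileable domain.

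\begin{definition}\label{regular}
An interior point $(x_0,t_0)$ of $\mathfrak{R}$ is \emph{regular} if the following hold in some neighborhood $\mathfrak{U}$ of it.
\begin{enumerate}
\item We have $\mathfrak{L}=\{x<\gamma(t)\}$, where $\gamma$ is analytic with $\gamma(t_0)=x_0$, $\fl=\gamma'(t_0)\in(0,1)$, and $\mathfrak{q}=\gamma''(t_0)/2<0$. On the \emph{facet} $\{x>\gamma(t)\}$, the function $H^*$ is constant.
\item The complex slope extends continuously to $\{x\le\gamma(t)\}$, with $f(x_0,t_0)=z_0=\fl/(1-\fl)$. For some real analytic $S$ with $S(z_0)=0$, the number $f(x,t)$ is a critical point of
\[
z\mapsto S(z)-(x-x_0)\log z+(t-t_0)\log(1+z).
\]
At $(x,t)=(x_0,t_0)$, this critical point has multiplicity exactly two.
\end{enumerate}
\end{definition}

In the polygonal case, consider a point of the arctic boundary that lies in the open set $\fP$, at which $\nabla H^*$ is continuous, and which is not a cusp, a tacnode, or a point with tangent in a lattice direction. Every such point is regular after a symmetry of the lattice. This is due to \cite{KO,ADPZ}; see \cite[Lemma 2.3, Proposition 3.3, Lemma 3.7]{AH}. In particular, all points covered by \cite[Theorem 2.10]{AH} are regular.

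On a general domain, a few stray walks may cross the facet without affecting $H^*$, and they can change the edge statistics. The following condition excludes this. We will show that it always holds in the polygonal case.

\begin{assumption}\label{frozen}
There are integers $K=K_n$ such that, for each compact subset $\mathfrak{K}$ of $\mathfrak{U}\cap\{x>\gamma(t)\}$, we have $\sH=K$ on $n\mathfrak{K}$ with probability $1-\OO(n^{-1})$.
\end{assumption}

\subsection{Edge Statistics Results}

Let $\mathcal{A}_1>\mathcal{A}_2>\cdots$ be the Airy line ensemble, and set $\mathcal{R}_j(\tau)=\mathcal{A}_j(\tau)-\tau^2$. At finitely many times, $\mathcal{R}$ is a determinantal point process with kernel (see \cite{PS,BK})
\begin{equation}\label{airy}
\cK(\tau,X;\tau',X')=-\mathbf{1}_{\tau>\tau'}\frac{e^{-(X-X')^2/4(\tau-\tau')}}{\sqrt{4\pi(\tau-\tau')}}
+\frac{1}{(2\pi\ii)^2}\iint\frac{e^{U^3/3+\tau U^2-XU}}{e^{U'^3/3+\tau'U'^2-X'U'}}\frac{\dd U'\dd U}{U-U'}.
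\end{equation}
Here $U$ runs from $e^{-\pi\ii/3}\infty$ to $e^{\pi\ii/3}\infty$, and $U'$ runs to its left, from $e^{-2\pi\ii/3}\infty$ to $e^{2\pi\ii/3}\infty$. The distribution function of $\mathcal{R}_1(0)$ is the Tracy--Widom function $F_2$. At a regular point, put
\[
\fs=\Big(\frac{\fl^2(1-\fl)^2}{4|\mathfrak{q}|}\Big)^{1/3};\qquad \fr=\frac{2\fs^2}{\fl(1-\fl)}.
\]
These are the constants of \cite{AH}. Given a centering $\fc_n$, interpolate the walks linearly and define
\begin{equation}\label{scaled}
\mathsf{X}_j(\tau)=\fs^{-1}n^{-1/3}\Big(\mathsf{x}_{K-j+1}(nt_0+\fr n^{2/3}\tau)-\fc_n-\fl\fr n^{2/3}\tau\Big).
\end{equation}

\begin{thm}\label{main}
In the polygonal case, let $(x_0,t_0)$ be any regular point, and let $K=nH^*(x_0,t_0)$. There are real numbers $\fc_n$, with $|\fc_n-nx_0|\le(\log n)^C$, for which the following two statements hold.
\begin{enumerate}
\item For any fixed $k\ge1$, $L>0$, and $\tau_1<\cdots<\tau_k$, we have uniformly over $y_{ij}\ge-L$ that
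\begin{equation}\label{rateA}
\PP\bigg(\bigcap_{i,j=1}^k\{\mathsf{X}_j(\tau_i)\le y_{ij}\}\bigg)=\PP\bigg(\bigcap_{i,j=1}^k\{\mathcal{R}_j(\tau_i)\le y_{ij}\}\bigg)+\OO(n^{-1/3}).
\end{equation}
\item We have
\begin{equation}\label{rateB}
\sup_{x\in\mathbb{Z}}\bigg|\PP\big(\mathsf{x}_K(\lfloor nt_0\rfloor)<x\big)-F_2\Big(\frac{x-\fc_n}{\fs n^{1/3}}\Big)\bigg|\le n^{-2/3+o(1)}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{general}
For general domains $\sR_n$, let $(x_0,t_0)$ be a regular point satisfying Assumption \ref{frozen}. There are $\fc_n=nx_0+o(n)$ and $(\fl_n,\fs_n,\fr_n)\to(\fl,\fs,\fr)$ such that \eqref{rateA} and \eqref{rateB} hold, with $(\fl,\fs,\fr)$ replaced by $(\fl_n,\fs_n,\fr_n)$ in \eqref{scaled} and \eqref{rateB}.
\end{thm}

The next statement shows that no normalization improves the rate in \eqref{rateA}.

\begin{cor}\label{sharp}
Under the hypotheses of either theorem,
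\[
\lim_{n\to\infty}n^{1/3}\inf_{a\in\mathbb{R},\,b>0}\ \sup_{y\in\mathbb{R}}\Big|\PP\big(\mathsf{x}_K(\lfloor nt_0\rfloor)\le a+by\big)-F_2(y)\Big|=\frac{\max F_2'}{2\fs}.
\]
\end{cor}

\begin{proof}
By \eqref{rateB}, the largest atom of $\mathsf{x}_K(\lfloor nt_0\rfloor)$ has mass $(\max F_2'+o(1))/(\fs n^{1/3})$. Any continuous distribution function is at distance at least half of this. By \eqref{rateB} again, $a=\fc_n-1/2$ and the scale $b$ used there attain this bound asymptotically.
\end{proof}

\begin{rem}
Each $\mathcal{R}_j(\tau)$ has a bounded density on half-lines $[-L,\infty)$. So, in Theorem \ref{main}, the choice $\fc_n=nx_0$ gives \eqref{rateA} with error $n^{-1/3}(\log n)^C$. For ensembles with the Bernoulli Gibbs property, finite-dimensional convergence to $\mathcal{R}$ implies uniform convergence on compact sets \cite[Theorem 4.1]{DNV}; see \cite[Remark 3.14]{AH}. This recovers the conclusion of \cite[Theorem 2.10]{AH}. We expect that $\fc_n-nx_0$ is bounded, but have not proved it.
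\end{rem}

\section{Convergence of Edge Statistics}\label{Convergence}

In this section we prove both theorems, assuming three propositions. From now on we translate the limit shape so that $(x_0,t_0)=(0,0)$, and the lattice so that $(\lfloor nx_0\rfloor,\lfloor nt_0\rfloor)$ is the origin.

\subsection{Estimates for the Correlation Kernel}

Define the plane waves
\[
E_z(x,t)=z^x(1+z)^{-t}.
\]
We write $z=z_0e^s$ and $\zeta=z_0e^{s'}$, and regard functions of $z$ near $z_0$ also as functions of $s$. Derivatives of $S$ and $h_n$ are taken in $s$. The curve $x=\gamma(t)$ is where the critical point in Definition \ref{regular} is double, and expanding this condition gives $\mathfrak{q}=-\fl^2(1-\fl)^2/(2S'''(0))$. Hence $S=\fs^3s^3/3+\OO(s^4)$.

\begin{prop}\label{kernel}
Adopt the hypotheses of Theorem \ref{general}. There are a constant $\mathfrak{a}>0$, events $\mathcal{E}_n$ of probability $1-\OO(n^{-1})$, and real analytic functions $h_n(s)$ and $\Theta_n(s,s')$ on $|s|,|s'|<4\mathfrak{a}$, with the following properties.
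\begin{enumerate}
\item We have $|S'''-2\fs^3|\le\fs^3/100$ on this disk, and $h_n/n\to S$ locally uniformly. Moreover, $\Theta_n(s,s)=1$ and $|\Theta_n|\le n^C$.
\item For each $s_*\in[-\mathfrak{a},\mathfrak{a}]$, we have $|\Theta_n|\le C$ on the bidisk of radius $(\log n)^{-C}$ about $(s_*,s_*)$.
\item Given $\mathcal{E}_n$, the occupied sites within distance $cn$ of the origin form a determinantal process. At $p=(x,t)$ and $q=(x',t')$, its kernel is
\[
\cK_n(p,q)=-\mathbf{1}_{t>t'}\binom{t-t'}{x-x'}+\frac{1}{(2\pi\ii)^2}\int_\Gamma\int_{\Gamma'}\frac{e^{h_n(s)}E_\zeta(q)}{e^{h_n(s')}E_z(p)}\,\frac{\Theta_n(s,s')}{e^{s-s'}-1}\,\dd s'\dd s+\OO(e^{-cn}).
\]
Here $\Gamma$ runs from $\mathfrak{a}(1-2\ii)$ to $\mathfrak{a}(1+2\ii)$, and $\Gamma'$ runs to its left, from $\mathfrak{a}(-1-2\ii)$ to $\mathfrak{a}(-1+2\ii)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{center}
In the polygonal case, $h_n'-nS'=\OO((\log n)^3)$ on $|s|\le\mathfrak{a}$.
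\end{prop}

\begin{prop}\label{freeze}
In the polygonal case, every regular point satisfies Assumption \ref{frozen}, with $K=nH^*(x_0,t_0)$.
\end{prop}

\subsection{Proofs of Theorems \ref{main} and \ref{general}}

\begin{proof}[Proof of Theorem \ref{general}]
Let $s_n$ be the unique zero of $h_n''$ near $0$. It is real and tends to $0$. Set $z_n=z_0e^{s_n}$ and $R_n=\partial_s\Theta_n(s_n,s_n)=-\partial_{s'}\Theta_n(s_n,s_n)$, and define
\begin{equation}\label{parameters}
\fc_n=h_n'(s_n)+R_n;\quad \fl_n=\frac{z_n}{1+z_n};\quad \fs_n=\Big(\frac{h_n'''(s_n)}{2n}\Big)^{1/3};\quad \fr_n=\frac{2\fs_n^2}{\fl_n(1-\fl_n)}.
\end{equation}
By Proposition \ref{kernel}(2) and Cauchy's estimates, $R_n$ and the second derivatives of $\Theta_n$ near $(s_n,s_n)$ are at most $(\log n)^C$. To a site $p=(x,t)$ and a point $s$ associate
\[
\tau=\frac{t}{\fr_nn^{2/3}};\qquad X=\frac{x+\frac12-\fc_n-\fl_nt}{\fs_nn^{1/3}};\qquad U=\fs_nn^{1/3}(s-s_n),
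\]
and define $\tau',X',U'$ likewise from $q$ and $s'$. We take $\tau,\tau'$ bounded. Put
\[
\widehat{\cK}_n(p,q)=\fs_nn^{1/3}E_{z_n}(p)\,\cK_n(p,q)\,E_{z_n}(q)^{-1}.
\]
We restrict to a window $|x|,|x'|\le c_0n$, with $c_0$ so small that the error in Proposition \ref{kernel}(3) stays exponentially small after this conjugation. Outside an event of probability $\OO(n^{-1})$, the event $\mathcal{E}_n$ holds and $\sH=K$ at the right end of the window. The occupied sites of each row of the window are then $\mathsf{x}_K>\mathsf{x}_{K-1}>\cdots$.

Deform $\Gamma$ to the two segments joining its endpoints to $U=k+1$, and $\Gamma'$ to those joining its endpoints to $U'=-k-1$. They make angles $\arctan2+o(1)$ with the real axis. By Proposition \ref{kernel}(1), on $\Gamma$ we have
\[
\Real\big(h_n(s)-h_n(s_n)-h_n'(s_n)(s-s_n)\big)\le C-c|U|^3,
\]
and on $\Gamma'$ the same bound holds for the negative of the left side. For $X\ge-y_*$ we also have $|e^{-XU}|\le e^{-(k+1)X+y_*|U|}$. Hence, if $X,X'\ge-y_*$ with $0\le y_*\le(\log n)^{1/2}$, the parts of the contours at distance more than $n^{-1/4}$ from $s_n$ contribute $\OO(e^{-cn^{1/4}-(k+1)(X+X')})$. On the remaining parts, Taylor expansion gives
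\begin{align*}
h_n(s)-h_n(s_n)-\log\frac{E_z(p)}{E_{z_n}(p)}+\Big(R_n-\frac12\Big)(s-s_n)
&=\frac{U^3}{3}+\tau U^2-XU+\frac{\kappa_nU^4}{n^{1/3}}+\OO\Big(\frac{|\tau U^3|}{n^{1/3}}+\frac{|U|^5}{n^{2/3}}\Big),\\
\frac{\Theta_n(s,s')e^{-(R_n-1/2)(s-s')}}{e^{s-s'}-1}&=\frac{1+\OO\big(n^{-2/3+o(1)}(|U|+|U'|)^2\big)}{s-s'},
\end{align*}
where the $\kappa_n$ are bounded real numbers.

To prove \eqref{rateA}, take the rows $t=\lfloor\fr_nn^{2/3}\tau_i\rfloor$ and $y_*=L+1$. Let $p$ lie in row $i$ and $q$ in row $j$. By the above, the integral terms of $\widehat{\cK}_n(p,q)$ and $\cK(\tau_i,X;\tau_j,X')$ differ by $\OO(n^{-1/3}e^{-(k+1)(X+X')})$. The conjugated binomial term is a binomial probability with parameter $\fl_n$, multiplied by $\fs_nn^{1/3}$. By Stirling's formula and Chernoff's bound, it differs from the Gaussian in \eqref{airy} by $\OO(n^{-1/3}e^{-(k+1)|X-X'|})$. This term is present only if $i>j$.

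So, after a further conjugation by $e^{-iX+jX'}$, the kernel $\cK$ and its derivatives in $X,X'$ are $\OO(e^{-(X+X')/2})$, and $\widehat{\cK}_n-\cK=\OO(n^{-1/3}e^{-(X+X')/2})$. Consider the joint generating function of the numbers of points in finitely many disjoint subintervals of $[-y_*,\infty)$ in these rows. It is a Fredholm series. By Hadamard's inequality, the series for the two processes differ by $\OO(n^{-1/3})$ on the unit polydisk, so the same holds for each coefficient. The event in \eqref{rateA} involves boundedly many coefficients. Rounding times and thresholds moves $\mathsf{X}_j(\tau_i)$ and $y_{ij}$ by $\OO(n^{-1/3})$, and so \eqref{rateA} follows.

To prove \eqref{rateB}, take $\tau=\tau'=0$ and $y_*=(\log n)^{1/2}$. Since $F_2(1-y_*)\le e^{-cy_*^3}$, we may assume by monotonicity that $y=(x-\fc_n)/(\fs_nn^{1/3})\ge-y_*$. The factors $e^{y_*|U|}$ and $e^{y_*|U'|}$ cost $\exp(Cy_*^{3/2})=n^{o(1)}$. Therefore,
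\[
\widehat{\cK}_n=\cK+\kappa_nn^{-1/3}\cK^{(1)}+\OO\big(n^{-2/3+o(1)}e^{-X-X'}\big),
\]
where $\cK^{(1)}$ is the integral in \eqref{airy} with the extra factor $U^4-U'^4$. The substitution $(U,U')\mapsto(-U',-U)$ shows that $\cK$ is symmetric in $(X,X')$ and that $\cK^{(1)}$ is antisymmetric. As in \cite{FF}, this removes the first order correction, in the following way.

Divide $(y,\infty)$ into cells of length $(\fs_nn^{1/3})^{-1}$, whose midpoints are the values of $X$. Let $P$ be the orthogonal projection of $L^2(y,\infty)$ onto functions constant on cells, and let $B_0=P\cK P$. Regard $\widehat{\cK}_n$ as constant on cells and zero beyond the window. In the norm $|\tr B|+\|B\|_{\mathrm{HS}}$, we have
\[
\widehat{\cK}_n=B_0+B_1+\OO(n^{-2/3+o(1)});\qquad \cK=B_0+B_2+\OO(n^{-2/3+o(1)}).
\]
Here $B_1$ is antisymmetric, $B_2=P\cK(1-P)+(1-P)\cK P$, and both have norm at most $n^{-1/3+o(1)}$. For $i=1,2$, the function $\lambda\mapsto\det(1-B_0-\lambda B_i)$ is even, by transposition and by conjugation with $2P-1$, respectively. Moreover, $|\det(1-B)|\le\exp(|\tr B|+\|B\|_{\mathrm{HS}}^2/2)$ and $\|B_0\|_{\mathrm{HS}}^2\le\tr B_0\le Cy_*^{3/2}$. So the determinant and its first two derivatives are at most $n^{o(1)}$ on the unit ball about $B_0$. It follows that $\det(1-\widehat{\cK}_n)$ and $\det(1-\cK)=F_2(y)$ are both within $n^{-2/3+o(1)}$ of $\det(1-B_0)$. This is \eqref{rateB}.
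\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{freeze}, Theorem \ref{general} applies. By Proposition \ref{center} and \eqref{parameters}, the numbers $s_n$, $\fl_n-\fl$, $\fs_n-\fs$, $\fr_n-\fr$ are $\OO(n^{-1}(\log n)^3)$, and $|\fc_n|\le(\log n)^C$. The effect of replacing $(\fl_n,\fs_n,\fr_n)$ by $(\fl,\fs,\fr)$ is thus absorbed in the errors of \eqref{rateA} and \eqref{rateB}.
\end{proof}

\section{Exact Formulas Near a Frozen Corner}\label{Exact}

Throughout Sections \ref{Exact}, \ref{Apriori}, and \ref{ProofKernel}, we adopt the hypotheses of Theorem \ref{general}.

\subsection{The Corner}

Set $a=10^{-3}$. We choose a small constant $r>0$, then a much smaller constant $\varepsilon>0$, and then let $n$ be large. In these three sections, $o(1)$ denotes a quantity that can be made arbitrarily small by such choices. We use the coordinates
\begin{equation}\label{coordinates}
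\xi=\frac{x-\fl t}{\fs^3r^2n};\qquad \theta=\frac{\fl(1-\fl)t}{2\fs^3rn};\qquad u=\frac{s}{r};\qquad N=\fs^3r^3n.
\end{equation}
Put $\mathfrak{a}=ra$, and let $\fD$ be the set of $z$ with $|u|\le4a$.

Let $t_1<t_2$ be the integer parts of the times at which $\theta=-1$ and $\theta=1$. Set $x_i=\lfloor n\gamma(t_i/n)+\varepsilon n\rfloor$ and $\sv_i=(x_i,t_i)$, and define the wedges of sites $\mathsf{Q}_i=\{x\ge x_i,\ x-t\ge x_i-t_i\}$. Let $\mathcal{E}_n$ be the event that all sites of
\[
(\mathsf{Q}_1\cup\mathsf{Q}_2)\cap\{x<x_2+\varepsilon n,\ x-t<x_1-t_1+\varepsilon n\}
\]
are empty. After rescaling, this L-shaped set lies in a compact part of the facet, so $\PP(\mathcal{E}_n)=1-\OO(n^{-1})$. Remove the triangles of these sites from $\sR_n$, and call the result $\sR$. It has one hole. Given $\mathcal{E}_n$, the tiling of $\sR$ is uniform, and we work with this measure from now on.

Let $\sv_c=(x_2,t_c)$, where $t_c=t_1+x_2-x_1$. The hole has a diagonal side $\sW=[\sv_1,\sv_c]$, bordered by white triangles of $\sR$, and a vertical side $\sB=[\sv_c,\sv_2]$, bordered by black ones. We write $w\in\sW$ and $b\in\sB$ for these triangles. Let $\sC\subset\sR$ be the triangular region bounded by $\sW$, $\sB$, and the \emph{base} $[\sv_1,\sv_2]$. The origin lies inside $\sC$, at distance of order $n$ from its boundary.

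A boundary edge of $\sR$ is \emph{white} if it belongs to a white triangle of $\sR$. A \emph{white arc} is a maximal run of consecutive white edges. The side $\sW$ is a white arc, and a different white arc $\sW'$ begins at $\sv_2$. To each white edge we attach an \emph{outer} black triangle, so that every white triangle has three black neighbors. For a function $\psi$ on black triangles, define a function on white triangles by
\[
(\sK\psi)(x,t)=\psi(x,t)-\psi(x,t-1)-\psi(x-1,t-1).
\]
Note that $\sK(1/E_\zeta)=0$. Restricted to functions vanishing on outer triangles, $\sK$ is a Kasteleyn matrix for $\sR$, since all tilings of $\sR$ extend in the same way to $\sR_n$. Let $G(b,w)$ be its inverse. By \cite{Ken},
\begin{equation}\label{kenyon}
\PP(\text{$w_i$ is matched with $b_i$ for all $i$})=\det[G(b_i,w_j)]\prod_i\sK(w_i,b_i).
\end{equation}
In particular, the occupied sites are determinantal with kernel $\cK_n(p,q)=\mathbf{1}_{p=q}-G(p,q)$.

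\subsection{An Operator on Boundary Data}\label{Operator}

A \emph{potential} is a complex function $\beta$ on the inner and outer black triangles of the universal cover of $\sR$, which is constant on the outer triangles of each lifted white arc, and which changes by a constant under the deck transformation. Let $V$ be the space of potentials, modulo constants and modulo single-valued potentials vanishing on all outer triangles.

Fix $z,\zeta\notin\{0,-1\}$ and set $\mu=E_z/E_\zeta$. For a potential $\beta$, the function $\rho=\sK(\beta/E_\zeta)$ is single-valued. Put
\begin{equation}\label{psi}
\psi=\beta/E_\zeta-G\rho,
\end{equation}
where $G\rho=0$ on outer triangles. Then $\sK\psi=0$. Define a function $\Omega$ on the vertices of the cover, up to a constant, as follows. Its increments along the horizontal, diagonal, and vertical sides of a black triangle $b$, oriented rightwards or upwards, are
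\begin{equation}\label{increments}
\psi(b)E_z(b),\qquad \frac{1}{1+z}\psi(b)E_z(b),\qquad -\frac{z}{1+z}\psi(b)E_z(b).
\end{equation}
Each equals $\pm\psi(b)E_z(w)$, where $w$ is the white triangle across that side. The increments sum to zero around $b$, and to $\pm E_z(w)\sK\psi(w)=0$ around a white triangle $w$ of $\sR$. So $\Omega$ exists. When $\psi$ is replaced by $1/E_\zeta$, the quantities \eqref{increments} are the increments of $\zeta\mu/(z-\zeta)$. Now let
\begin{equation}\label{betaprime}
\beta'(b)=\beta(b)\mu(\sv)-\frac{z-\zeta}{\zeta}\,\Omega(\sv),
\end{equation}
where $\sv$ is the lower left vertex of $b$ if $b$ is inner, and an endpoint of its white edge if $b$ is outer. Moving $\sv$ along a side of $b$ changes \eqref{betaprime} by
\begin{equation}\label{move}
\pm\frac{z-\zeta}{\zeta}E_z(w)\,(G\rho)(b).
\end{equation}
This vanishes for outer $b$, so $\beta'$ is constant along white arcs. Adding a constant to $\beta$ adds a constant to $\beta'$, so $\beta'$ is a potential. If $\beta$ is single-valued and vanishes on outer triangles, then $\psi=0$ and $\beta'$ is trivial in $V$. Hence $\beta\mapsto\beta'$ defines a linear map $A(z,\zeta):V\to V$. It is rational in $(z,\zeta)$, with poles only where a variable lies in $\cP=\{0,-1,\infty\}$, and $A(z,z)$ is the identity.

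Let $\mathbf{e}\in V$ be the class of the indicator of the outer triangles of $\sW$. Let $\ell(\beta)=\beta(\sW)-\beta(\sW')$, for lifts of these arcs joined by a lift of $\sB$. Define
\[
T(z,\zeta)=\ell\big(A(z,\zeta)\mathbf{e}\big),\qquad\text{so that}\qquad T(z,z)=\ell(\mathbf{e})=1.
\]
For this class, \eqref{psi} is the solution $\psi_\zeta$ of $\sK\psi=0$ that equals $1/E_\zeta$ on the outer triangles of $\sW$ and vanishes on the other outer triangles. If we normalize $\Omega=\zeta\mu/(z-\zeta)$ on $\sW$, then
\begin{equation}\label{TOmega}
T(z,\zeta)=\frac{z-\zeta}{\zeta}\,\Omega(\sv_2).
\end{equation}

\subsection{The Correlation Kernel}

\begin{lem}\label{exact}
For sites $p=(x,t)$ and $q=(x',t')$ in $\sC$, at distance at least $10$ from its boundary,
\begin{equation}\label{exactkernel}
\cK_n(p,q)=-\mathbf{1}_{t>t'}\binom{t-t'}{x-x'}+\frac{1}{(2\pi\ii)^2}\oint\oint T(z,\zeta)\frac{E_\zeta(q)}{E_z(p)}\frac{\dd\zeta\,\dd z}{z(z-\zeta)},
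\end{equation}
where $z$ runs over a large circle and $\zeta$ over a small circle about $0$.
\end{lem}

\begin{proof}
Let $g(b)=(2\pi\ii)^{-1}\oint E_\zeta(q)E_\zeta(b)^{-1}\dd\zeta/\zeta$. Write $g=g^++g^-$, where $g^+$ is the restriction of $g$ to times at least $t'$. Then $g^+(b)$ counts Bernoulli paths from $q$ to $b$, and $\sK g^\pm=\pm\mathbf{1}_q$. The function $g^+$ vanishes on the outer triangles of $\sW$. The function $g^-$ is supported in the quadrant below and to the right of $q$, which avoids the base. Let $\widetilde{g}$ equal $g^-$ in $\sC$ and on the outer triangles of $\sW$, and $0$ elsewhere. Then
\begin{equation}\label{first}
G(\cdot,q)=\frac{1}{2\pi\ii}\oint\psi_\zeta(\cdot)E_\zeta(q)\frac{\dd\zeta}{\zeta}-\widetilde{g},
\end{equation}
because both sides vanish on outer triangles and are sent to $\mathbf{1}_q$ by $\sK$.

Next compute $\Omega(\sv_2)/E_z(p)$ along the following path. Start at the vertex $\sv\in\sW$ with abscissa $x+1$, go up to $(x+1,t+1)$, go diagonally to $\sB$, and go up to $\sv_2$. Take the constant term of the expansion at $z=\infty$. The initial value $\zeta\mu(\sv)/(z-\zeta)$ contributes $1/E_\zeta(p)$. By \eqref{increments}, the steps up to time $t$ give polynomials vanishing at $0$, the next step gives $-\psi_\zeta(p)z/(1+z)$, and all later steps give $\OO(z^{-1})$. Hence
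\[
\psi_\zeta(p)=\frac{1}{E_\zeta(p)}-\frac{1}{2\pi\ii}\oint\frac{\Omega(\sv_2)}{E_z(p)}\frac{\dd z}{z}.
\]
Inserting this and \eqref{TOmega} into \eqref{first} shows that $g^+(p)-G(p,q)$ is the double integral term in \eqref{exactkernel}.
\end{proof}

\subsection{Positivity}

Let $\Pi$ be the set of sites with $x_1\le x<x_2$ and $x_2-t_2\le x-t<x_1-t_1$. Given the tiling, call a Bernoulli path $\pi$ on $[t_1,t_2]$ \emph{free} if $\pi(t_1)\ge x_1$, $\pi(t_2)\ge x_2$, and it visits no occupied site of $\Pi$. The first two conditions confine $\pi$ to $\Pi\cup\mathsf{Q}_1\cup\mathsf{Q}_2$. The third then says that $\pi$ stays to the right of every walk meeting $\Pi$. So, a translate of a free path to the right is free.

\begin{lem}\label{positive}
Let $z,\zeta>0$. Let $B$ be a Bernoulli random walk independent of the tiling, with $B(t_1)=0$ and jump probability $z/(1+z)$. Let $\mathsf{M}$ be the least integer for which $\mathsf{M}+B$ is free. Then
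\begin{equation}\label{rains}
T(z,\zeta)=\Big(\frac{1+\zeta}{1+z}\Big)^{t_1}\,\EE\big[(z/\zeta)^{\mathsf{M}}\big]>0.
\end{equation}
Moreover, whenever $0<z_2<z_1<\zeta_1<\zeta_2$,
\begin{equation}\label{tp}
\frac{T(z_1,\zeta_1)\,T(z_2,\zeta_2)}{(\zeta_1-z_1)(\zeta_2-z_2)}\ge\frac{T(z_1,\zeta_2)\,T(z_2,\zeta_1)}{(\zeta_2-z_1)(\zeta_1-z_2)}.
\end{equation}
\end{lem}

\begin{proof}
Computing \eqref{TOmega} along $\sB$ gives
\begin{equation}\label{wall}
T(z,\zeta)=\mu(\sv_c)+\frac{z(\zeta-z)}{\zeta(1+z)(1+\zeta)}\sum_{b\in\sB,\,w\in\sW}\frac{E_z(b)\,G(b,w)}{E_\zeta(w)}.
\end{equation}
Let $\mathsf{N}(b,w)$ be the number of Bernoulli paths from $w$ to $b$ through empty sites of $\Pi$. We claim that each minor of $G|_{\sB\times\sW}$ is the expectation of the same minor of $\mathsf{N}$.

Indeed, let $J$ be a matrix of indeterminates supported on $\sW\times\sB$. A term of $\det(\sK+J)$ of degree $j$ corresponds to a configuration of walks in which $j$ additional walks start on $\sW$ and $j$ walks end on $\sB$. At its starting or ending time, such a walk is adjacent to the hole. All starts occur by time $t_c$, and no end occurs earlier. So the walks that end are exactly the additional ones, and erasing them leaves a tiling. The terms associated with a given tiling sum to its own term in $\det\sK$, times the determinant of $\sK+J$ restricted to its empty sites in $\Pi$. On those sites, $\sK$ is unitriangular with inverse $\mathsf{N}$. Thus $\det(1+GJ)=\EE\det(1+\mathsf{N}J)$, which proves the claim.

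Let $T_{\mathsf{N}}$ denote \eqref{wall} with $\mathsf{N}$ in place of $G$. For $z<\zeta$, we next show that
\begin{equation}\label{freepaths}
\frac{\zeta}{\zeta-z}\,T_{\mathsf{N}}(z,\zeta)=\sum_{\pi\text{ free}}\frac{E_z(\pi(t_2),t_2)}{E_\zeta(\pi(t_1),t_1)}.
\end{equation}
Let $\psi(p)$ be the sum of $1/E_\zeta(\pi(t_1),t_1)$ over paths that start with $\pi(t_1)\ge x_1$, end at $p$, and avoid the occupied sites of $\Pi$. Then $\psi=1/E_\zeta$ on $\mathsf{Q}_1$, and $\psi(b)=\sum_{w\in\sW}\mathsf{N}(b,w)/((1+\zeta)E_\zeta(w))$ on $\sB$. The sum $\sum_{x\ge x_2}\psi(x,t)E_z(x,t)$ equals $\zeta\mu(\sv_c)/(\zeta-z)$ at $t=t_c$. From $t$ to $t+1$, it increases by $\psi(b)E_z(b)z/(1+z)$, where $b=(x_2-1,t)$. Evaluating it at $t_2$ gives \eqref{freepaths}.

Summing the geometric series over translates of $\pi$, and taking expectations, gives \eqref{rains} for $z<\zeta$. Both sides are rational, so it holds for all $z,\zeta>0$. Finally, the matrix counting free paths between given endpoints is totally nonnegative, by the Lindstr\"om--Gessel--Viennot lemma. So the Cauchy--Binet formula and \eqref{freepaths} give \eqref{tp} for $T_{\mathsf{N}}$. The difference of its two sides is a deterministic linear combination of minors of $\mathsf{N}$ of orders $0$, $1$, and $2$. Taking expectations gives \eqref{tp} for $T$.
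\end{proof}

\section{Gauges and A Priori Bounds}\label{Apriori}

In this section we show that $T$ is polynomially bounded after division by a factor $e^{h(z)-h(\zeta)}$.

\subsection{Monomer Inequalities}

Let $Z(w,b)$ be the number of perfect matchings of $\sR\setminus\{w,b\}$, divided by the number of tilings of $\sR$. Set $Z=0$ if either triangle is not in $\sR$. Then $|G(b,w)|\le Z(w,b)$ and $\sum_{b\sim w}Z(w,b)=1$. The first inequality below is of the type used in \cite{JSV}.

\begin{lem}\label{monomer}
If $w'\sim b'$ in $\sR$, then $Z(w,b')Z(w',b)\le2Z(w,b)$. If $b,b',b''$ are the three neighbors of a white triangle $w'$ of $\sR$, then
\begin{equation}\label{triangle}
Z(w,b)\le Z(w,b')+Z(w,b'')+\mathbf{1}_{w=w'}.
\end{equation}
The same holds with the colors exchanged.
\end{lem}

\begin{proof}
The first bound is trivial if $w=w'$ or $b=b'$. Otherwise, superimpose a matching missing $w,b'$ and one missing $w',b$. The alternating path from $b'$ ends at $w$ or at $b$. Exchange the two matchings along it, and add the edge $w'b'$ to the one that then misses both $w'$ and $b'$. In each of the two cases, this injectively produces a tiling and a matching missing $w,b$. For \eqref{triangle} with $w\ne w'$, rematch $w'$ with $b$.
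\end{proof}

A \emph{gauge} is a function $F\ge0$ on white triangles such that
\begin{equation}\label{gauge}
F(w)Z(w,b)\le2F(w'),\qquad\text{for all $w$ and all $b\sim w'$}.
\end{equation}
By Lemma \ref{monomer}, any function $\nu\ge0$ defines a gauge $F_\nu(w')=\max_{b\sim w'}\sum_w\nu(w)Z(w,b)$, and $F_\nu\ge\nu/3$.

Let $z_t=f(\gamma(t),t)$. Then $z_t/(1+z_t)=\gamma'(t)$, so $z_t$ decreases in $t$. Near the origin, define
\[
\phi(x,t)=\Real\big(S(z)-x\log z+t\log(1+z)\big),
\]
with $z=f(x,t)$ for $x\le\gamma(t)$ and $z=z_t$ for $x\ge\gamma(t)$. Put $\phi_n(p)=n\phi(p/n)$. In the liquid region, $\nabla\phi=(-\log|f|,\log|1+f|)$. In the facet,
\begin{equation}\label{super}
\partial_x\phi=-\log z_t;\qquad \partial_t\phi=\log(1+z_t)-(x-\gamma(t))\,\partial_t\log z_t\ge\log(1+z_t).
\end{equation}

\begin{lem}\label{liquid}
Let $\mathfrak{K}\subset\mathfrak{L}$ be a compact convex set near the origin, and let $\eta>0$. There is $c>0$ such that every gauge satisfies
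\[
F(w')e^{-\phi_n(w')}\ge c\,e^{-\eta|w-w'|}F(w)e^{-\phi_n(w)},\qquad\text{for $w,w'\in n\mathfrak{K}$}.
\]
\end{lem}

\begin{proof}
The main theorem of \cite{Agg} states that, if $p_n/n$ tends to a liquid point, then the tiling around $p_n$ converges locally to the ergodic Gibbs measure with the slope of $H^*$ at that point. Conditioning on $\mathcal{E}_n$ does not affect this. Let $f$ be the complex slope there. By \cite[Section 4]{KOS}, the Gibbs measure satisfies \eqref{kenyon} with a kernel $G_f$ such that
\begin{equation}\label{kos}
G_f(b,w)=\pm\frac1\pi\Imag\bigg(\frac{E_f(w)/E_f(b)}{x-tf/(1+f)}\big(1+\OO(|b-w|^{-1})\big)\bigg),\qquad (x,t)=b-w.
\end{equation}

We claim that $G(b,w)\to G_f(b,w)$ for $b,w$ at bounded distance from $p_n$. Induct on their graph distance, and take a shortest path $w=w_1,b_1,\ldots,w_j,b_j=b$. In \eqref{kenyon} for the edges $w_ib_i$, every entry other than $G(b,w)$ involves a smaller distance. The cofactor of $G(b,w)$ is, up to sign, the probability of the edges $w_{i+1}b_i$. Along a shortest path, one of the two alternating families of edges is parallel. So the latter lozenges are either all parallel or consecutive in one chain. They therefore occur in a tiling of the plane, and have positive probability under any liquid Gibbs measure. The claim follows.

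The values of $E_f$ at the three neighbors of a white triangle have non-real ratios. So, for any large fixed $L$, the claim and \eqref{kos} give
\[
\max_{b\sim w'}|G(b,w)|\ge c_1L^{-1}e^{\phi_n(w')-\phi_n(w)},\qquad\text{if $L\le|w-w'|\le4L$}.
\]
By compactness, this holds uniformly near $n\mathfrak{K}$ for large $n$, with $c_1$ independent of $L$. Apply \eqref{gauge} along a chain of at most $|w-w'|/L+2$ such steps, with $L$ large in terms of $\eta$.
\end{proof}

Let $\sC^+$ be the part of $\sR$ within distance $10$ of $\sC$.

\begin{lem}\label{cap}
For $w,b\in\sC^+$, we have $Z(w,b)\le\exp(\phi_n(b)-\phi_n(w)+C\varepsilon n)$, where $C$ does not depend on $\varepsilon$.
\end{lem}

\begin{proof}
Call a triangle near $\sC$ \emph{deep} if $x\le n\gamma(t/n)-\varepsilon n$. For deep $w$ and $b$, apply Lemma \ref{liquid} to the gauge $F_\nu$ with $\nu=\mathbf{1}_w$, which is at most $1$ at $w$.

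Now suppose $g\ge0$ satisfies $g(b)\le g(b')+g(b'')+e^{\phi_n(b)}$ for all triples as in \eqref{triangle}, vanishes outside $\sR$, and is at most $e^{\phi_n}$ on deep triangles. We show that $g\le e^{\phi_n+C\varepsilon n}$ on $\sC^+$. First bound $g(x,t)$ using $g(x,t+1)$ and $g(x-1,t)$. These moves avoid the hole, and each decreases $x-n\gamma(t/n)$ by at least $\fl/2$. Iterating $C\varepsilon n$ times gives the bound in the layer $|x-n\gamma(t/n)|\le2\varepsilon n$.

In the rest of the facet, bound $g(x,t+1)$ using $g(x,t)$ and $g(x-1,t)$, starting from row $t_1$, whose facet part to the left of the hole lies in the layer. By \eqref{super},
\[
e^{\phi_n(x,t)}+e^{\phi_n(x-1,t)}\le(1+C/n)\,e^{\phi_n(x,t+1)}.
\]
So, from one row to the next, the bound on $ge^{-\phi_n}$ is at most multiplied by $1+C/n$ and increased by $1$. This proves the assertion.

Applying it to a multiple of $Z(w,\cdot)$ gives the lemma for deep $w$. Then fix $b\in\sC^+$ and repeat the argument with the colors exchanged and $-\phi$ in place of $\phi$. The moves across the layer are now $(-1,0)$ and $(-1,-1)$, and the induction in the facet runs down from row $t_2$.
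\end{proof}

From now on, fix the gauge $F=F_\nu$, where $\nu=e^{\phi_n}$ on $\sC^+$ and $\nu$ is positive and sufficiently small elsewhere. Then $F>0$, and $\log F=\phi_n+o(N)$ on $\sC^+$. Define
\[
W_z(w)=\log\big(F(w)|E_z(w)|\big);\qquad \llbracket\beta\rrbracket_z=\max_w\max_{b,b'\sim w}|\beta(b)-\beta(b')|\,e^{-W_z(w)}.
\]
Let $\delta(z)$ be the spherical distance from $z$ to $\cP$.

\begin{lem}\label{Abound}
The potential \eqref{betaprime} satisfies $\llbracket\beta'\rrbracket_z\le Cn^2(\delta(z)\delta(\zeta))^{-C}\llbracket\beta\rrbracket_\zeta$.
\end{lem}

\begin{proof}
We omit powers of $\delta(z)\delta(\zeta)$. Since $\sK(1/E_\zeta)=0$, we have $|\rho|\le C\llbracket\beta\rrbracket_\zeta F$. By \eqref{gauge}, $|G\rho(b)|\le Cn^2\llbracket\beta\rrbracket_\zeta F(w)$ for $b\sim w$. Two neighbors $b,b'$ of $w$ share a vertex $\sv$. By \eqref{move},
\[
|\beta'(b)-\beta'(b')|\le|\beta(b)-\beta(b')||\mu(\sv)|+C|E_z(w)|\big(|G\rho(b)|+|G\rho(b')|\big)\le Cn^2\llbracket\beta\rrbracket_\zeta e^{W_z(w)}.\qedhere
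\]
\end{proof}

\subsection{Level Sets of the Weight}

Put $\cW_u=N^{-1}(\phi_n+\log|E_z|)$, so that $W_z/N=\cW_u+o(1)$ on $\sC^+$. In the coordinates \eqref{coordinates}, we have $N^{-1}\log(E_z/E_{z_0})=\xi u-\theta u^2+\OO(r)$, and the equation for the complex slope is $u^2+2\theta u-\xi=\OO(r)$. Hence the arctic boundary is $\xi=\xi_\theta=-\theta^2+o(1)$, the base is $\xi=-1+o(1)$, and $z_t$ has coordinate $u_\theta=-\theta+o(1)$. Integrating $\nabla\phi$ gives, for bounded $\xi,\theta,u$,
\begin{equation}\label{model}
\cW_u=\tfrac23\theta^3+(\theta+\Real u)\xi-\theta\Real u^2+o(1).
\end{equation}
These approximations also hold for first derivatives. In the facet, where $\xi$ can be as large as $C/r$, we have exactly
\begin{equation}\label{affine}
\cW_u(\xi,\theta)=\cW_u(\xi_\theta,\theta)+(\Real u-u_\theta)(\xi-\xi_\theta).
\end{equation}

For real $|\alpha|\le4a$, consider the horizontal segment from the arctic boundary to $\sW\cup\sB$, in the row where $u_\theta=\alpha$ up to rounding. Let $\mathsf{L}_\alpha^-$ be this segment, continued down to $\sv_c$ if it ends on $\sB$. Let $\mathsf{L}_\alpha^+$ be the same segment, continued up to $\sv_c$ if it ends on $\sW$. Let $p_\alpha$ be its left endpoint. For $|u|\le4a$,
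\begin{equation}\label{rays}
\begin{aligned}
\cW_u&\le\cW_u(p_\alpha)+o(1)\quad\text{on $\mathsf{L}_\alpha^-$, if $\Real u\le\alpha$};\\
\cW_u&\ge\cW_u(p_\alpha)-o(1)\quad\text{on $\mathsf{L}_\alpha^+$, if $\Real u\ge\alpha$}.
\end{aligned}
\end{equation}
On the segment, this is immediate from \eqref{affine}. On the continuation we have $\xi-\xi_\theta\ge c/r$, so the change in the second term of \eqref{affine} dominates the change in the first.

\subsection{The Mountain Pass}

A \emph{route} is a sequence of black triangles in which consecutive ones are adjacent to a common white triangle of $\sR$, which is either closed or joins two outer triangles, and which has no other repetitions or outer triangles. Its \emph{level} is the maximum of $W_z$ over the white triangles used. Let $\Phi(z)$ be the least level of a route from $\sW$ to a different white arc. It is continuous, and $\Phi(\overline{z})=\Phi(z)$.

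\begin{lem}\label{pass}
Let $z\in\fD$. Then $|\Phi(z)|\le N/10$, and $\mathbf{e}$ has a representative with $\llbracket\beta\rrbracket_z\le e^{-\Phi(z)}$. Moreover, some route from $\sW$ to $\sW'$ within $\sC^+$ has level at most $\Phi(z)+C$.
\end{lem}

\begin{proof}
On the arctic boundary, \eqref{model} equals $-\theta^3/3-\theta^2\Real u-\theta\Real u^2+o(1)$. Go from $\sW$ along $\mathsf{L}_{4a}^-$, then up the arctic boundary to the base, and then to $\sW'$. By \eqref{rays}, we have $\cW_u\le6a$ on this curve. Similarly, $\cW_u\ge-6a$ on the curve that follows $\mathsf{L}_{-4a}^+$ from $\sB$, then the arctic boundary down to the base, and then the base to $\sv_1$. Every route from $\sW$ to another white arc meets the second curve. This gives $|\Phi|\le N/10$.

For the second claim, let $\beta$ be the indicator of the black triangles that can be reached from $\sW$ through white triangles with $W_z<\Phi(z)$.

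On the base, \eqref{model} is within $6a$ of $2\theta^3/3-\theta$. So $W_z\ge N/4$ there for $\theta\le-1/2$, and $W_z\le-N/4$ for $\theta\ge1/2$. For $|\theta|\le1/2$, the derivative of $\cW_u$ along the base is at most $-1/4$. By Lemma \ref{liquid} with $\eta$ small, $W_z$ increases by at most $C$ along any upward stretch of this middle part. Now follow an optimal route until it first uses a white triangle within distance $3$ of the base. Since its level is at most $N/10$, this happens where $\theta>-1/2$. Continue up the base to $\sW'$, and erase loops. Since $\Phi\ge-N/10$, the resulting level is at most $\Phi(z)+C$.
\end{proof}

\begin{cor}\label{poly}
There is a real analytic $h_n$ in the interior of $\fD$, with $h_n(z_0)=0$ and $|\Real h_n|\le N$, such that $\Theta_n=e^{h_n(\zeta)-h_n(z)}T(z,\zeta)$ satisfies $|\Theta_n|\le n^C$. Moreover, $\Phi-\Real h_n$ has oscillation $\OO(\log n)$ on $\fD$.
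\end{cor}

\begin{proof}
Apply Lemma \ref{Abound} to the representative given by Lemma \ref{pass} at $\zeta$, and sum the increments of $\beta'$ along the route given at $z$. This yields $|T(z,\zeta)|\le n^Ce^{\Phi(z)-\Phi(\zeta)}$. Let $\Phi^0$ be the harmonic extension of $\Phi|_{\partial\fD}$. The maximum principle allows us to replace $\Phi$ by $\Phi^0$ in either variable of this bound, or in both. Replacing it in one variable and setting $z=\zeta$ gives $|\Phi-\Phi^0|\le C\log n$. Take $\Real h_n=\Phi^0-\Phi^0(z_0)$.
\end{proof}

\section{Proof of the Kernel Estimate}\label{ProofKernel}

In this section we prove Proposition \ref{kernel}, with $h_n$ and $\Theta_n$ given by Corollary \ref{poly}.

\subsection{Regularity from Positivity}

\begin{lem}\label{improve}
There are absolute constants $\eta,C>0$ with the following property. Let $\Theta$ be analytic on the unit bidisk, with $\Theta(z,z)=1$ and $|\Theta|\le M$. Suppose that $\Theta\ge0$ at real points, and that $\Theta$ satisfies \eqref{tp} whenever $-1<z_2<z_1<\zeta_1<\zeta_2<1$. Then $|\Theta|\le\max\{C,M^{1-\eta}\}$ on the bidisk of radius $1/10$.
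\end{lem}

\begin{proof}
Let $v\le0$ be subharmonic on the unit disk. By the Riesz representation and Harnack's inequality, its average over any subinterval of $[-1/2,1/2]$ of length $1/10$ is at least $C\sup_{|z|\le1/10}v$. Suppose $|\Theta|>M^{1-\eta}$ somewhere on the small bidisk, and apply this fact to $\log|\Theta/M|$ in each variable. We find $z_2\in[-0.4,-0.3]$, $z_1\in[0,0.1]$, and $\zeta_2\in[0.3,0.4]$ with
\[
\Theta(z_2,z_1)\ge M^{1-C\eta};\qquad \Theta(z_1,\zeta_2)\ge M^{1-C\eta}.
\]
Assume that $M$ is large and $\eta$ is small, and set $\zeta_1=z_1+M^{-1/2}$. By Cauchy's estimates, $\Theta(z_2,\zeta_1)\ge M^{1-C\eta}/2$. By positivity and Cauchy's estimates,
\[
\Theta(z_1,\zeta_1)\le\Theta(z_1,z_1+M^{-1/2})+\Theta(z_1,z_1-M^{-1/2})\le2+C.
\]
So the left side of \eqref{tp} is at most $CM^{3/2}$, while the right side is at least $cM^{2-2C\eta}$. This bounds $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}, parts (1) and (2)]
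The inequality \eqref{tp} is preserved by increasing affine changes of variable, and by the positive factors $e^{h_n(\zeta)-h_n(z)}$. So Lemma \ref{improve} applies to $\Theta_n$ on any bidisk in the $(z,\zeta)$ coordinates, contained in $\fD^2$ and centered at a real diagonal point. Starting from $|\Theta_n|\le n^C$ and iterating $C\log\log n$ times gives part (2).

The bound on $S'''$ holds for small $r$, so only the convergence of $h_n/n$ remains. For real $s\in[-\mathfrak{a},\mathfrak{a}]$, differentiating \eqref{rains} on the diagonal gives
\[
h_n'(s)+\partial_s\Theta_n(s,s)=\EE[\mathsf{M}]-\frac{t_1z}{1+z}.
\]
By the limit shape theorem and Assumption \ref{frozen}, the rightmost walk meeting $\Pi$ converges to $\gamma$ after rescaling. By the law of large numbers for $B$, the right side divided by $n$ therefore tends to $\max_t(\gamma(t)-tz/(1+z))=S'(s)$. Here the constraints at $\sv_1$ and $\sv_2$ are inactive, because $\varepsilon$ is small. By part (2), $h_n'/n\to S'$ on this interval. Since $\Real h_n/n$ is bounded, Vitali's theorem completes the proof.
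\end{proof}

\subsection{Localization of the Contours}

\begin{proof}[Proof of Proposition \ref{kernel}, part (3)]
In the $u$-plane, let $\Gamma$ be the polygonal path through $a-2a\ii$, $2a-2a\ii$, $2a+2a\ii$, $a+2a\ii$. Let $\Gamma'$ be its reflection in the imaginary axis. Since $\dd\zeta\,\dd z/(z(z-\zeta))=\dd s'\dd s/(e^{s-s'}-1)$, it suffices to show that replacing the circles in \eqref{exactkernel} by these arcs causes an error $\OO(e^{-cn})$. We take $|p|,|q|\le cn$, with $c$ so small that $|E_z(p)|$ and $|E_z(q)|$ are $e^{o(N)}$ on $\fD$.

Let $\mathsf{P}^-$ be a lattice path that starts on $\sW$, follows $\mathsf{L}_a^-$ and its row leftwards until just past the base, and then runs up the base, just outside $\sC$, to $\sv_2$. Let $\mathsf{P}^+$ consist of $\mathsf{L}_{-a}^+$, the rest of its row in $\sC$, and the part of the base below that row. Represent $\mathbf{e}$ by the indicator $\beta$ of the outer triangles of $\sW$ and the black triangles of $\sC$ below the row of $\mathsf{L}_{-a}^+$. Then $\rho$ is supported along $\mathsf{P}^+$. Along $\mathsf{P}^-$, we have $\beta=1$ up to a vertex $\sv$ with $(\xi,\theta)=(-1,-a)+o(1)$, and $\beta=0$ afterwards. Computing \eqref{TOmega} along $\mathsf{P}^-$ gives
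\begin{equation}\label{expand}
\frac{T(z,\zeta)}{z(z-\zeta)}=\frac{\mu(\sv)}{z(z-\zeta)}+\sum\pm\,G(b,w)\,\frac{E_z(w')}{z}\,\frac{1}{\zeta E_\zeta(b')}.
\end{equation}
The sum has $\OO(n^2)$ terms, in which $b\sim w'$ lie along $\mathsf{P}^-$ and $w\sim b'$ lie along $\mathsf{P}^+$.

The first term of \eqref{expand} contributes zero on the circles. Indeed, $\sv$ has smaller abscissa than $q$, so there is no pole at $\zeta=0$. On $\Gamma\times\Gamma'$ it is $\OO(e^{-aN})$, since $N^{-1}\log|E_z(\sv)/E_{z_0}(\sv)|=-\Real u+a\Real u^2+o(1)$.

For the other terms, the double integral factors. Consider
\[
J(w')=\frac{e^{\phi_n(w')}}{2\pi\ii}\int\frac{E_z(w')}{E_z(p)}\frac{\dd z}{z},
\]
and write $J_\circ$ and $J_\Gamma$ for its values on the large circle and on $\Gamma$. We claim that
\begin{equation}\label{J}
|J_\circ|+|J_\Gamma|\le e^{(a^3/3+o(1))N};\qquad |J_\circ-J_\Gamma|\le e^{(-11a^3/3+o(1))N}.
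\end{equation}

First let $w'$ lie along $\mathsf{L}_a^-$ or its row. It is earlier than $p$, so the integrand has no pole at $-1$. Move the circle to $\Real u=a$, and move $\Gamma$ to the arc $|\Imag u|\le2a$ of this circle. On that arc, \eqref{model} and \eqref{rays} give $\cW_u(w')\le a^3/3-a(\Imag u)^2+o(1)$. On the whole circle, the modulus of the integrand is proportional to a positive power of $|1+z|$, so it decreases with $|\arg z|$. This gives \eqref{J}.

Next let $w'$ lie along the base, so that $\theta\ge-a-o(1)$. There,
\[
\cW_u(w')=\tfrac23\theta^3-\theta-\Real u-\theta\Real u^2+o(1).
\]
For $u\in\Gamma$ and $\theta\in[-a,1]$, the main term is largest at $\theta=-a$ and $u=a\pm2a\ii$, where it equals $-11a^3/3$. This bounds $J_\Gamma$. If $w'$ is later than $p$, then the integrand is $\OO(z^{-2})$ at infinity, and $J_\circ=0$. Otherwise, $E_z(w')/E_z(p)$ is a Laurent polynomial with nonnegative coefficients. Its constant term is at most its value at $u=2a\in\Gamma$, so $J_\circ$ obeys the same bound as $J_\Gamma$. This proves \eqref{J}.

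The bounds \eqref{J} also hold for $e^{-\phi_n(b')}(2\pi\ii)^{-1}\int E_\zeta(q)E_\zeta(b')^{-1}\dd\zeta/\zeta$, over the small circle and over $\Gamma'$. The proof is the same, since \eqref{model} is odd under $(\theta,u)\mapsto(-\theta,-u)$. For $b'$ along the base and earlier than $q$, the integral over the circle now vanishes because there is no pole at $0$. By Lemma \ref{cap}, $|G(b,w)|\le\exp(\phi_n(w')-\phi_n(b')+o(N))$. So each term of the sum in \eqref{expand} contributes an error of at most $e^{(-10a^3/3+o(1))N}$.
\end{proof}

\section{The Centering on Polygons}\label{Centering}

In this section we prove Proposition \ref{center}. Now $n^{-1}\sR$ is, up to moving its vertices by $\OO(n^{-1})$, a fixed polygon with one hole. The space $V$ is its first cohomology relative to the white arcs. So we may identify these spaces, with their integer lattices, for all large $n$. Let $d=\dim V$. Distances between values of $z$ are spherical, unless written as absolute values.

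\subsection{A Family of Norms}

The increment of a potential along a route is an integer functional $\lambda$ on $V$, with coefficients $\OO(n^2)$. These functionals span $V^*$. Let $\Phi_\lambda(z)$ be the least level of a route with functional $\lambda$. For $z\notin\cP$, define norms on $V$ and on its exterior powers by
\begin{equation}\label{norm}
\|v\|_z=\max_\lambda|\lambda(v)|e^{-\Phi_\lambda(z)};\qquad \|v_1\wedge\cdots\wedge v_k\|_z=\max_{\lambda_1,\ldots,\lambda_k}\big|\det[\lambda_i(v_j)]\big|\prod_{i=1}^ke^{-\Phi_{\lambda_i}(z)}.
\end{equation}
Up to factors depending on $d$, these are the norms induced by one Hermitian product on $V$.

The norm $\|v\|_z$ is within a factor $Cn^2$ of the infimum of $\llbracket\beta\rrbracket_z$ over representatives of $v$. One direction follows by summing along routes. For the other, take $v$ real and identify all outer triangles to one point. The condition $\llbracket\beta\rrbracket_z\le\|v\|_z$ is then a system of difference constraints. Such a system is solvable if no simple cycle violates it, and the simple cycles are the routes. Therefore, by Lemma \ref{Abound} and the definition of $W_z$,
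\begin{gather}
\|A(z,\zeta)v\|_z\le\big(n/(\delta(z)\delta(\zeta))\big)^C\|v\|_\zeta;\label{Anorm}\\
|\Phi_\lambda(z)-\Phi_\lambda(\zeta)|\le Cn\Big(\Big|\log\Big|\frac{z}{\zeta}\Big|\Big|+\Big|\log\Big|\frac{1+z}{1+\zeta}\Big|\Big|\Big).\label{lipschitz}
\end{gather}
Take determinants in a fixed integer basis of $V$, and write $\|v_1\wedge\cdots\wedge v_d\|_z=|\det(v_j)|e^{\omega(z)}$.

\begin{lem}\label{frame}
There is a rational function $\mathbf{c}:\mathbb{C}\to V$, with poles only in $\cP$ and of order $\OO(n)$, such that $Y=(\mathbf{c},\mathbf{c}',\ldots,\mathbf{c}^{(d-1)})$ has the following properties. The entries of $Y^{-1}Y'$ are rational of degree at most $C$. We have $\det Y=z^j(1+z)^{j'}Q(z)$, where $j,j'=\OO(n)$, the polynomial $Q$ has degree at most $C$, and
\begin{equation}\label{volume}
\omega(z)+\log\big(|z|^j|1+z|^{j'}\|Q\|\big)=\OO\big(\log(n/\delta(z))\big).
\end{equation}
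Here $\|Q\|$ is the largest modulus of a coefficient. If $\cZ$ is the union of $\cP$ and the zeros of $Q$, then, as a map from $\mathbb{C}^d$ to $(V,\|\cdot\|_z)$,
\begin{equation}\label{Ybounds}
\|Y(z)\|\le(n/\delta(z))^C;\qquad \|Y(z)^{-1}\|\le(n/\dist(z,\cZ))^C.
\end{equation}
\end{lem}

\begin{proof}
Near each $p\in\cP$, we have $\omega(z)=j_p\log\delta(z)+\OO_n(1)$ for an integer $j_p=\OO(n)$. Set $\chi=z^{j_0}(1+z)^{j_{-1}}$, $\widetilde{\omega}=\omega-\log|\chi|$, and $D(z,\zeta)=\chi(z)\chi(\zeta)^{-1}\det A(z,\zeta)$. Then $D(z,z)=1$, and \eqref{Anorm} gives
\begin{equation}\label{detbound}
|D(z,\zeta)|\le\big(n/(\delta(z)\delta(\zeta))\big)^Ce^{\widetilde{\omega}(\zeta)-\widetilde{\omega}(z)}.
\end{equation}
A nonzero rational function has as many zeros as poles. Applying this to $D$ in each variable gives $|j_0+j_{-1}+j_\infty|\le C$. So, in each variable, $D$ lies in a fixed finite-dimensional space $\mathcal{F}$ of rational functions with poles in $\cP$.

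Any $g\in\mathcal{F}$ satisfies $|g(z)|\le C\delta(z)^{-C}|g(\zeta)|$ for all $z$, and for $\zeta$ in at least two thirds of the area of $\fD$. Given $z$ and $z'$, choose $\zeta$ for which this holds for both $D(z,\cdot)$ and $D(\cdot,z')$. Then $D(z,z)=D(z',z')=1$ and \eqref{detbound} give
\begin{equation}\label{omegaconstant}
\widetilde{\omega}(z)\le\widetilde{\omega}(\zeta)+C\log\frac{n}{\delta(z)}\le\widetilde{\omega}(z')+C\log\frac{n}{\delta(z)\delta(z')}.
\end{equation}

Choose $v_0,\ldots,v_{d-1}$ of norm $1$ at $z_0$, whose wedge product has norm at least $c$. By \eqref{Anorm}, \eqref{lipschitz}, and Cauchy's estimates, the first $d$ derivatives of $A(\cdot,z_0)$ at $z_0$ have norm at most $n^C$. Since $A(z_0,z_0)$ is the identity, there is a polynomial $\mathbf{p}$ of degree less than $d$, with coefficients of norm at most $n^C$, such that $\mathbf{c}=A(z,z_0)\mathbf{p}(z)$ satisfies $\mathbf{c}^{(k)}(z_0)=v_k$ for $k<d$. The same estimates give $\|\mathbf{c}^{(k)}(z)\|_z\le(n/\delta(z))^C$ for $k\le d$.

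Hence, after enlarging $\mathcal{F}$, the determinant of any $d$ of these derivatives lies in $\chi^{-1}\mathcal{F}$. This gives the form of $\det Y$ and, by Cramer's rule, the bound on degrees. The quantity $|\det Y|e^\omega$ is at least $c$ at $z_0$ and at most $n^C$ on $\fD$, so \eqref{omegaconstant} gives \eqref{volume}. The bound on $Y^{-1}$ follows, since $|Q(z)|\ge c\|Q\|\dist(z,\cZ)^C$.
\end{proof}

\subsection{Splitting the Norms}

\begin{definition}
A family of norms of the form \eqref{norm} is \emph{$\eta$-split} on an open set if there are a basis $v_1,\ldots,v_d$ of $V$ and harmonic functions $g_1,\ldots,g_d$ such that, on this set,
\[
\log\|v_k\|_z\le g_k(z)+\eta;\qquad \log\|v_1\wedge\cdots\wedge v_d\|_z\ge\sum_kg_k(z)-\eta.
\]
We allow $\eta\ge1$ to depend on $z$.
\end{definition}

In this case, Cramer's rule gives $\log\|\sum_kc_kv_k\|_z=\max_k(\log|c_k|+g_k(z))+\OO(\eta)$, and similarly in exterior powers. So the logarithm of the norm of an analytic function with values in $\bigwedge^kV$ is within $\OO(\eta)$ of a subharmonic function. The first part of the next lemma is a WKB estimate; the use of non-critical paths in its proof follows \cite{KNPS}.

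\begin{lem}\label{split}
There are $\kappa>0$ and a set $\cZ_n\supseteq\cZ$ of at most $C$ points such that the following hold.
\begin{enumerate}
\item If $\dist(z,\cZ_n)\ge n^{-1}$, the norms are $\OO(n^{1-\kappa})$-split on the disk of radius $c\dist(z,\cZ_n)$ about $z$.
\item For $\varrho\le c$, they are $\OO(n\varrho+\log(n/\delta(z)))$-split on the punctured disk of radius $\varrho$ about any point of $\cP$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\in V$, the vector $\mathbf{x}=Y^{-1}v$ solves $\mathbf{x}'=-Y^{-1}Y'\mathbf{x}$. The eigenvalues of this system are algebraic functions of bounded degree. Form $\cZ_n$ by adding to $\cZ$ their poles and branch points, and the isolated zeros of the eigenvalues and of their differences. A nonconstant algebraic function of bounded degree takes each value boundedly often. If it has no zero on a disk, Bloch's theorem applied to its logarithm bounds its logarithmic derivative at the center. So, on a disk of radius $c\dist(z,\cZ_n)$, each nonzero eigenvalue or difference has relative variation $\OO(c)$.

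Parametrize this disk affinely by $|y|<1$. Let $a_1,\ldots,a_d$ be the eigenvalues of the system in the variable $y$, and set $\Lambda=\max\{n,|a_1(0)|,\ldots,|a_d(0)|\}\le n^C$. Since $Y^{-1}Y'$ is a companion matrix, rescaling the coordinates of $\mathbf{x}$ by factors $n^{\OO(1)}$ brings the system to the form $\mathbf{x}'=\Lambda M(y)\mathbf{x}$, with $M$ analytic and bounded. By \eqref{Ybounds}, $\log\|v\|_z=\log|\mathbf{x}(y)|+\OO(\log n)$.

Rotate $y$ so that the real part of each nonzero $a_j$ or $a_j-a_k$ is comparable in size to its modulus, and order the $a_j$ by decreasing real part. For $|y|\le c'$, the numbers $\Real(a_j\,\dd y)$ then have this same order along the segments from $-1/2$ to $y$ and from $y$ to $1/2$. Set $g_j(y)=\Real\int_{-1/2}^ya_j$ and $\eta=\Lambda^{1-\kappa}$, where $\kappa$ is small in terms of $d$. Cut the segments into pieces of length about $\Lambda^{-2/3}$. We need two estimates for the induced system on $\bigwedge^k\mathbb{C}^d$.

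First, along any of these segments and in either direction, the logarithm of the norm of the propagator is at most the sum of the $k$ largest increments of the $g_j$, plus $\OO(\eta)$. To see this, freeze the coefficient matrix on each piece, put it in Schur form, and conjugate by $\operatorname{diag}(\Lambda^{-i\kappa})$. The actual matrix, divided by $\Lambda$, then differs from the frozen diagonal one by $\OO(\Lambda^{-\kappa}+\Lambda^{C\kappa-2/3})$. The changes of basis cost $\OO(\Lambda^{2/3}\log\Lambda)$ in total.

Second, from $-1/2$ to $1/2$, this bound is attained up to $\OO(\eta)$ if $|a_k(0)-a_{k+1}(0)|\ge\eta$. Indeed, the frozen matrix, divided by $\Lambda$, then has a simple leading eigenvalue, with a gap of at least $c\Lambda^{-\kappa}$ in real part. Its spectral projection has norm at most $\Lambda^{C\kappa}$, and changes by at most $\Lambda^{C\kappa-2/3}$ between consecutive pieces. By Duhamel's formula, the propagator over one piece, divided by the leading exponential, is within $\Lambda^{C\kappa-1/3}$ of this projection. So a vector starting in the range of the first projection stays within relative distance $\Lambda^{-1/4}$ of the successive ranges. It loses at most a factor $2$ on each piece.

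Let $\sigma_1\ge\cdots\ge\sigma_d$ be the singular values of the propagator on $\mathbb{C}^d$ from $-1/2$ to $1/2$. Up to $\OO(\eta)$, the partial sums of the $\log\sigma_j$ are at most those of the $g_j(1/2)$. Equality holds at each gap, and also at $k=d$ by Liouville's formula. Between gaps, the $g_j(1/2)$ agree up to $\OO(\eta)$. Since the $\sigma_j$ are ordered, it follows that $\log\sigma_j=g_j(1/2)+\OO(\eta)$ for all $j$. By \eqref{lipschitz}, $\log\sigma_j=\OO(n)$. Hence $\Lambda=\OO(n)$.

Let $\mathbf{x}_j$ be the solutions whose values at $-1/2$ are the corresponding unit singular vectors. Apply the first estimate forwards from $-1/2$, and backwards from $1/2$. For $|y|\le c'$, this gives
\[
\log|\mathbf{x}_1\wedge\cdots\wedge\mathbf{x}_k|\le\sum_{j\le k}g_j+\OO(\eta);\qquad \log|\mathbf{x}_k\wedge\cdots\wedge\mathbf{x}_d|\le\sum_{j\ge k}g_j+\OO(\eta).
\]
The product of these two volumes is at least $|\mathbf{x}_k|\,|\mathbf{x}_1\wedge\cdots\wedge\mathbf{x}_d|$, and $\log|\mathbf{x}_1\wedge\cdots\wedge\mathbf{x}_d|=\sum_jg_j$. So $\log|\mathbf{x}_k|\le g_k+\OO(\eta)$, which proves (1).

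We prove (2) at $0$; the other two points are treated in the same way, in the coordinates $1+z$ and $1/z$. Put $\eta=n\varrho+\log(n/|z|)$. By \eqref{lipschitz}, the norms at two points of the disk with equal modulus agree up to a factor $e^{\OO(n\varrho)}$. So, by Cauchy's formula and \eqref{Ybounds}, the Laurent coefficient $v$ of $z^i$ in a column of $Y$ satisfies $\log\|v\|_z\le-i\log|z|+\OO(\eta)$.

One of the Laurent coefficients of $\det Y$ of order between $j$ and $j+C$ has modulus at least $n^{-C}\|Q\|$. It is a sum of at most $n^C$ determinants $\det(v_1,\ldots,v_d)$, where $v_k$ is the coefficient of some $z^{i_k}$ in column $k$, and $\sum_ki_k=j+\OO(1)$. Choose the largest of these determinants. By \eqref{volume}, its columns give the splitting, with $g_k=-i_k\log|z|$.
\end{proof}

Fix an integer $L\ge\max\{3,1/\kappa\}$, and set $m=n^L$. Let $\|\cdot\|_z'$ be the norms \eqref{norm} formed from the functionals of the polygon of size $m$, with each of its levels $\Phi_\lambda$ multiplied by $n/m$.

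\begin{lem}\label{rescale}
If the norms for size $m$ are $\eta$-split on a set, then the norms $\|\cdot\|'_z$ are $\OO(n\eta/m+\log n)$-split on it.
\end{lem}

\begin{proof}
A real vector $v$ lies in the pointed cone on which each $\lambda$ either vanishes or has the sign of $\lambda(v)$. So $v$ is a sum of at most $d$ vectors $v'$ on extreme rays of this cone. Each satisfies $|\lambda(v')|\le|\lambda(v)|$ for all $\lambda$, and is a multiple of an integer vector with entries at most $m^C$. Decompose the real and imaginary parts of each $v_k$ in this way. By multilinearity, we can select one summand from each, keeping at least a fraction $(2d)^{-d}$ of the determinant. After adding constants to the $g_k$, we may thus assume that the $v_k$ are integer vectors with entries at most $m^C$.

For such vectors, the nonzero prefactors in \eqref{norm} lie between $1$ and $m^C$. So passing to $\|\cdot\|_z'$ multiplies the logarithms of their norms by $n/m$, up to an error $\OO(\log m)$. Use the harmonic functions $ng_k/m$.
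\end{proof}

\subsection{Proof of Proposition \ref{center}}

Let $\mathcal{D}_k(z)$ be the logarithm of the norm of the identity map from $(\bigwedge^kV,\|\cdot\|_z)$ to $(\bigwedge^kV,\|\cdot\|_z')$.

\begin{lem}\label{maximum}
Each $\mathcal{D}_k$ has oscillation $\OO((\log n)^3)$ on $\fD$.
\end{lem}

\begin{proof}
Let $Y$ be given by Lemma \ref{frame} for size $n$. Let $g(z)$ be the logarithm of the norm of $\bigwedge^kY(z)$, as a map into $(\bigwedge^kV,\|\cdot\|_z')$. By \eqref{Ybounds}, $g\le\mathcal{D}_k+C\log(n/\delta)$ everywhere, and $g\ge\mathcal{D}_k-C\log n$ at distance at least $n^{-3}$ from $\cZ$.

We first claim that, near $\cP$,
\begin{equation}\label{growth}
g(z)\le C\log(1/\delta(z))+\OO_n(1),
\end{equation}
with $C$ independent of $n$. Consider the point $0$, the others being analogous. As $z\to0$, a route for size $m$ with least abscissa $x_*$ has level $x_*\log|z|+\OO_n(1)$. After scaling by $n/m$, it lies within bounded distance of a path of triangles with the same functional $\lambda$ in the polygon of size $n$. Summing increments along that path gives $|\lambda(v)|\le\OO_n(1)|z|^{nx_*/m-C}\|v\|_z$. Hence $\|v\|_z'\le\OO_n(1)|z|^{-C}\|v\|_z$, which gives \eqref{growth}.

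Fix $z_*\in\fD$. Let $\fD_*$ be the disk of radius $n^{-3}$ about $z_*$, and put
\[
\varrho(z)=\max\big\{\dist(z,\cZ_m\cup\{z_*\}),n^{-3}\big\}.
\]
For a large constant $C_1$, consider the measure on the sphere with density $C_1\varrho^{-2}\log n$, together with an atom of mass $2\pi C_1$ at each point of $\cP$. Its total mass is $\OO((\log n)^2)$. Subtract the uniform measure on $\fD_*$ of the same mass, and let $\Psi$ be the logarithmic potential with this difference as its Laplacian. Then $\Psi$ has oscillation $\OO((\log n)^3)$ on a neighborhood of $\fD$. By \eqref{growth}, $g+\Psi$ tends to $-\infty$ at $\cP$, so it attains its maximum at some point $z_1$.

Suppose that $\delta(z_1)\le n^{-2}$, say with $z_1$ near $0$. By Lemmas \ref{split}(2) and \ref{rescale}, on $0<|z|\le1/n$ the function $g$ is within $C\log(1/|z|)$ of a subharmonic function $g_0$. By \eqref{growth}, $g_0+C\log|z|$ extends subharmonically to $0$ for a suitable $C$. So does $\Psi-C_1\log|z|$. The maximum principle gives
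\[
(g+\Psi)(z_1)\le\max_{|z|=1/n}(g+\Psi)+(C_1-C)\log(n|z_1|)+C\log(1/|z_1|).
\]
For large $C_1$, this contradicts the choice of $z_1$.

Suppose next that $\delta(z_1)>n^{-2}$ and $\dist(z_1,z_*)>2n^{-3}$. The disk of radius $c\varrho(z_1)$ about $z_1$ avoids $\fD_*$, and the norms $\|\cdot\|_z'$ are $\OO(\log n)$-split on it. If $\dist(z_1,\cZ_m)\ge n^{-3}$, this follows from Lemmas \ref{split}(1) and \ref{rescale}. Otherwise $\varrho(z_1)=n^{-3}$, and by \eqref{lipschitz} the norms are constant on the disk up to a bounded factor. So the average of $g$ over its boundary is at least $g(z_1)-C\log n$. The average of $\Psi$ is at least $\Psi(z_1)+cC_1\log n$. For large $C_1$, this is again a contradiction.

Hence $\dist(z_1,z_*)\le2n^{-3}$. By \eqref{lipschitz}, $\mathcal{D}_k$ changes by $\OO(1)$ over distances $n^{-1}$ near $\fD$. It follows that $\sup_{\fD}g\le\mathcal{D}_k(z_*)+C(\log n)^3$, and then that $\sup_{\fD}\mathcal{D}_k\le\mathcal{D}_k(z_*)+C(\log n)^3$. As $z_*$ was arbitrary, the lemma follows.
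\end{proof}

\begin{proof}[Proof of Proposition \ref{center}]
Write $\Phi^{(n)}$ for the function $\Phi$ at size $n$, and let $z\in\fD$. By Lemma \ref{pass} and $\ell(\mathbf{e})=1$, we have $\log\|\mathbf{e}\|_z=-\Phi^{(n)}(z)+\OO(\log n)$, and the projection $v\mapsto\ell(v)\mathbf{e}$ has norm at most $n^C$. Since $\mathbf{e}$ is a fixed integer vector, the same holds for $\|\cdot\|_z'$, with $(n/m)\Phi^{(m)}$ in place of $\Phi^{(n)}$.

So the decomposition $V=\mathbb{C}\mathbf{e}\oplus\ker\ell$ is orthogonal for both norms, up to factors $n^C$. Consequently, $\|\mathbf{e}\|_z'/\|\mathbf{e}\|_z$ is within a factor $n^C$ of a singular value of the identity map between them. That is, for some $k=k(z)$, and with $\mathcal{D}_0=0$,
\[
\Phi^{(n)}(z)-\frac nm\Phi^{(m)}(z)=\mathcal{D}_k(z)-\mathcal{D}_{k-1}(z)+\OO(\log n).
\]
By Lemma \ref{maximum}, the left side takes values in a union of $d$ intervals of length $\OO((\log n)^3)$. It is continuous and $\fD$ is connected, so its oscillation is $\OO((\log n)^3)$. By Corollary \ref{poly},
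\[
\osc_{\fD}\Real\Big(\frac{h_n}{n}-\frac{h_m}{m}\Big)\le\frac{C(\log n)^3}{n}.
\]
Sum this over the sizes $n,n^L,n^{L^2},\ldots$, and use Proposition \ref{kernel}(1). We find that $\Real(h_n-nS)$ has oscillation $\OO((\log n)^3)$ in the interior of $\fD$. The gradient estimate for harmonic functions completes the proof.
\end{proof}

\appendix

\section{Proof of Proposition \ref{freeze}}\label{Freezing}

We use three known results.
\begin{enumerate}
\item For each $\eta>0$, we have $\max|\sH-nH^*(\cdot/n)|\le\eta n$ with probability at least $1-e^{-cn}$. This follows from \cite{CKP} and \cite[Theorem 21]{CEP}.
\item Uniform non-intersecting Bernoulli bridges are stochastically increasing in their endpoints, and in their left and right boundaries \cite[Lemma 18]{CEP}; see \cite[Lemma 3.15]{AH}.
\item Inside $\fP$, the left boundary of the interior of a level set $\{H^*=k\}$ is locally the graph of a concave function of $t$ \cite[Theorem 4.2]{DSS}; see \cite[Proposition B.1]{AH}.
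\end{enumerate}

Let $k=H^*(x_0,t_0)$ and $K=\lceil nk\rceil$. Let $p=(x_*,t_*)\in\fP$ be an interior point of $\{H^*=k\}$, where $t_*$ is not the ordinate of a vertex of $\fP$. We will show that $\sH\ge K$ at the lattice point nearest $np$, with probability at least $1-e^{-cn}$. Since $\sH$ is monotone in an open cone of directions, finitely many such points give the same bound on any compact subset of the facet. Rotating the polygon by $\pi$ gives $\sH\le\lfloor nk\rfloor$ there. This proves the proposition, including the integrality of $nk$.

Move left from $p$ until reaching $\partial\fP$ or the end of the set where $H^*=k$. In the first case we reach a non-horizontal side on which $\sH=nk$, and the claim follows by monotonicity. In the second case, we reach a point of the curve in (3). Continue it to a maximal open interval $I\ni t_*$, as a concave function $\widetilde{\gamma}$ with slopes in $[0,1]$, such that $(\widetilde{\gamma}(t),t)\in\fP$, $H^*<k$ to its left, and $H^*=k$ on a segment to its right. At each end of $I$, either the limit point lies on $\partial\fP$, or $H^*>k$ immediately to its right.

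Fix a small $\eta>0$. Then choose $\alpha>0$ much smaller, such that $H^*$ takes no value in $(k-2\alpha,k)$ at a vertex of $\fP$. Put $j=\lfloor\alpha n\rfloor$. Consider the horizontal chords of $\fP$ through the graph of $\widetilde{\gamma}$. Their endpoints, and the vertices of $\fP$ on them, have height at most $k-2\alpha$ to the left of the graph, and at least $k$ to its right. So the particles on these chords with labels $K-j,\ldots,K$ form Bernoulli walks throughout $nI$.

Outside an event of probability $e^{-cn}$, the following two bounds hold. First, $\mathsf{x}_{K-j}(t)\le n\widetilde{\gamma}(t/n)$ throughout $nI$, by (1). Second, $\mathsf{x}_K(t)\le n\widetilde{\gamma}(t/n)+\eta n$ at the first and last integer times of $nI$. If $H^*>k$ immediately to the right of the limit point, this also follows from (1). If the limit point is on $\partial\fP$, it holds deterministically, because the boundary height there equals $nk$.

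Condition on the endpoints of the walks $K-j+1,\ldots,K$ and on the rest of the tiling. By concavity, $\widetilde{\gamma}$ lies to the left of a supporting line at $t_*$. By (2), we may remove the right boundary of these walks, move their left boundary to this line (dilated by $n$), and move their endpoints to consecutive sites starting $2\eta n$ to its right. We obtain the walks of a tiling of a $j\times b\times b'$ hexagon, where $b+b'=\OO(n)$, conditioned to stay to the right of the line.

Without the conditioning, the probability that an extreme walk follows a given trajectory is at most the number of tilings of the $(j-1)\times b\times b'$ hexagon divided by that of the $j\times b\times b'$ hexagon. By MacMahon's formula, this ratio is
\[
\binom{j+b-1}{b}\binom{j+b+b'-1}{b}^{-1}\le e^{Cn\alpha\log(1/\alpha)}\binom{b+b'}{b}^{-1}.
\]
So its law has density at most $e^{Cn\alpha\log(1/\alpha)}$ with respect to a single uniform bridge. By Hoeffding's inequality, for small $\alpha$ both extreme walks stay within $\eta n$ of straight segments, with probability at least $1-e^{-cn}$. In particular, the conditioning is negligible, and $\mathsf{x}_K(\lfloor nt_*\rfloor)\le n\widetilde{\gamma}(t_*)+4\eta n$ with probability at least $1-e^{-cn}$. Taking $5\eta<x_*-\widetilde{\gamma}(t_*)$ proves the claim. \qed

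\end{document}
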